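# Bilinear embeddings from contractivity alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morelato and Poggio proved a dimension-free bilinear embedding for divergence-form operators with bounded first-order terms and subcritical real potentials, under a pointwise generalized $p$-ellipticity condition. We prove it in the whole interior of the range of exponents where the semigroups are contractive. For dimension-free estimates this range is optimal up to endpoints. The result covers systems, unbounded drifts and complex potentials, and its trilinear case answers a question of Carbonaro, Dragičević, Kovač and Škreb. We also prove a bilinear embedding for every $C_0$-semigroup of contractions on a single space $L^p$, $1<p<\infty$. It follows that the generator of every such semigroup has a bounded $H^\infty$-calculus, with no positivity assumption.

## 1. Introduction

Throughout, $q=p/(p-1)$, $p^*=\max(p,q)$ and $J_r\xi=|\xi|^{r-2}\xi$, with $J_r0=0$. We write $(\xi|\eta)$ for the Hermitian product of vectors and $\langle f,g\rangle=\int(f|g)$.

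### 1.1. Previous results

**Bilinear embeddings.** Dimension-free bilinear embeddings for divergence-form operators were proved by Dragičević and Volberg [DV] for real coefficients, and by Carbonaro and Dragičević [CD2, CD3] for $p$-elliptic complex coefficients. Poggio added first-order terms [P1] and negative potentials [P2].

The most general result I know is the main theorem of Morelato and Poggio [MP]. It concerns scalar operators
$$Lu=-\operatorname{div}(A\nabla u)+b\cdot\nabla u-\operatorname{div}(cu)+Vu \tag{1}$$
with $A$ bounded and elliptic, $b,c$ bounded, and $V\in L^1_{\rm loc}$ real. Their class $\mathcal{BP}_p$ requires $|\bar b-c|\le K\sqrt{V_+}$ and, for some $\alpha\ge0$, $\sigma\in[0,1)$, $\mu>0$,
$$\int V_-|w|^2\le\alpha\int|\nabla w|^2+\sigma\int V_+|w|^2, \tag{2}$$
$$\operatorname{Re}\big((A-\tfrac{\alpha pq}4)\xi\,\big|\,\mathcal J_r\xi\big)+\operatorname{Re}(\bar b+\mathcal J_rc\,|\,\xi)+(1-\sigma)V_+\ge\mu\big(|\xi|^2+(1-\sigma)V_+\big). \tag{3}$$
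Here (2) holds on the form domain, $\mathcal J_r\xi=\xi+(r-2)\operatorname{Re}\xi$, and (3) holds a.e., for all $\xi\in\mathbb C^d$ and for both $r=p$ and $r=q$. If $b,c,V,\alpha$ vanish, (3) is $p$-ellipticity of $A$.

For two such operators, with potentials $V_1,V_2$ and semigroup orbits $u_1,u_2$ starting at $f_1,f_2$, they prove
$$\int_0^\infty\!\!\int_\Omega\prod_{j=1}^2\sqrt{|\nabla u_j|^2+|V_j||u_j|^2}\le C\|f_1\|_p\|f_2\|_q. \tag{4}$$
For pure second-order operators on $\mathbb R^d$, conical square functions [AHM] give related estimates with dimension-dependent constants.

**Trilinear embeddings.** Let $1/p_1+1/p_2+1/p_3=1$, and suppose there are no lower-order terms. In [CDKS], $\iint|\nabla u_1||\nabla u_2||u_3|$ is estimated when all three matrices are $\max_jp_j$-elliptic. On $\mathbb R^d$ it is enough there that each $A_j$ be $p_j$-elliptic and that $A_1,A_2$ also be $(1+p_1/p_2)$-elliptic. The authors ask whether this suffices on every open set, and suggest that it could be optimal.

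**Functional calculus.** The main application of (4) is a bounded $H^\infty$-calculus on $L^p$. For abstract contraction semigroups on $L^p$, $p\ne2$, such a calculus is known when the semigroup is positive, or dominated by a positive contraction semigroup; see [HP, KW]. The optimal angle for symmetric contraction semigroups is in [CD1], and the recent papers [EGH, He] also assume contractivity on all $L^r$. To my knowledge, the case of a general contraction semigroup on $L^p$ was open. See [F] for this circle of problems.

### 1.2. New results

Let $\Omega\subset\mathbb R^d$ be open, and let functions take values in $\mathbb C^N$. Let $\mathscr V$ be one of the following spaces, where $\Gamma\subset\partial\Omega$ is closed and closures are taken in $W^{1,2}(\Omega)$:

- (a) $W^{1,2}_0(\Omega)$;
- (b) $W^{1,2}(\Omega)$;
- (c) the closure of $\{u\in W^{1,2}(\Omega):\operatorname{dist}(\operatorname{supp}u,\Gamma)>0\}$;
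- (d) the closure of $C_c^\infty(\mathbb R^d\setminus\Gamma)|_\Omega$.

A family of such spaces is *compatible* if all are of types (a), (b), (c), or all are of types (a), (d). For pairs this is Assumption BE, under which (4) is proved in [MP].

Given $0\le m\in L^1_{\rm loc}(\Omega)$, put
$$Du=(\nabla u,\sqrt m\,u),\qquad \mathcal F=\{u\in\mathscr V:Du\in L^2\}.$$
A *$(\lambda,M)$-form* is a form on $\mathcal F$ satisfying
$$\mathfrak a(u,\varphi)=\int_\Omega(\mathbf A\,Du\,|\,D\varphi),\qquad \operatorname{Re}\mathfrak a(u,u)\ge\lambda\|Du\|_2^2,$$
where $\lambda>0$ and $\mathbf A$ is a measurable complex matrix function of operator norm at most $M$. Coercivity is required only after integration. The operator (1) corresponds to
$$\mathbf A=\begin{pmatrix}A&c/\sqrt m\\ b^T/\sqrt m&V/m\end{pmatrix}\qquad(0/0=0).$$
Thus $b,c,V$ may be complex and unbounded, provided $|b|^2+|c|^2+|V|\le Cm$.

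Such a form is densely defined, closed and sectorial. Let $T_t=e^{-tL}$ be its analytic semigroup, and set
$$I(\mathfrak a)=\{r\in(1,\infty):\|T_tf\|_r\le\|f\|_r\text{ for all }t>0,\ f\in L^2\cap L^r\}.$$
By Riesz–Thorin this is an interval. For $0<\varepsilon<1/p^*$, call $p$ *$\varepsilon$-interior* for $\mathfrak a$ if $r\in I(\mathfrak a)$ whenever $|1/r-1/p|\le\varepsilon$.

**Theorem A.** *Let $n\ge2$, $p_j\in(1,\infty)$ and $\sum_{j=1}^n1/p_j=1$. Let $\mathfrak a_1,\dots,\mathfrak a_n$ be $(\lambda,M)$-forms with compatible spaces $\mathscr V_j$ and arbitrary weights $m_j$. Suppose $p_j$ is $\varepsilon$-interior for $\mathfrak a_j$ for each $j$. Then, for $f_j\in L^2\cap L^{p_j}$ and $u_j=T^{\mathfrak a_j}_tf_j$,*
$$\int_0^\infty\!\!\int_\Omega|D_1u_1|\,|D_2u_2|\prod_{j=3}^n|u_j|\,dx\,dt\le C\prod_{j=1}^n\|f_j\|_{p_j}.$$
*The constant depends only on $p_1,\dots,p_n,\varepsilon,\lambda,M$. In particular it is independent of $\Omega$, $d$ and $N$.*

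Section 4 shows the following.

- The case $n=2$ strictly contains the main theorem of [MP], including its dimension-free constant.
- The contractivity hypothesis is necessary for a dimension-free estimate, up to endpoints.
- For $n=3$ and compatible boundary conditions, $p_j$-ellipticity of $A_j$ suffices on every open set. This answers the question of [CDKS] and improves their theorem even on $\mathbb R^d$. For example, for exponents $(4,2,4)$ the matrix $A_2$ need only be elliptic.

The second theorem uses no differential structure and only one exponent. Let $(\mathcal X,dx)$ be a $\sigma$-finite measure space, and let $L^p$ be the complex scalar Lebesgue space. For $0<\beta<1$ put $d\nu(t)=\frac{\beta}{\Gamma(1-\beta)}t^{-1-\beta}dt$.

**Theorem B.** *Let $1<p<\infty$, let $T_t=e^{-tL}$ be any $C_0$-semigroup of contractions on $L^p$, and let $P_s=e^{-sL^\beta}$. For all $f\in L^p$ and $g\in L^q$,*
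$$\int_0^\infty\!\!\int_0^\infty\!\!\int_{\mathcal X}|(1-T_t)P_sf|\,|(1-T_t^*)P_s^*g|\,dx\,d\nu(t)\,ds\le\frac{64(p^*-1)}{2-2^\beta}\|f\|_p\|g\|_q.$$

Let $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$. Let $H_0^\infty(\Sigma_\theta)$ denote the bounded holomorphic functions on $\Sigma_\theta$ with power decay at $0$ and $\infty$.

**Corollary C.** *Let $L$ be as in Theorem B.*

1. *For every $\theta\in(\pi/2,\pi)$, $L$ has a bounded $H^\infty(\Sigma_\theta)$-calculus:*
$$\|h(L)\|_{L^p\to L^p}\le C_\theta\,(p^*-1)\sup_{\Sigma_\theta}|h|,\qquad h\in H_0^\infty(\Sigma_\theta).$$
2. *Suppose the semigroup is analytic and contractive on $\Sigma_\phi$, $0<\phi\le\pi/2$. Then the same holds for every $\theta\in(\pi/2-\phi,\pi)$, with $C_{\theta,\phi}$ in place of $C_\theta$. In particular, $L$ has maximal regularity.*

The translation semigroup shows that the angle $\pi/2$ in part 1 cannot be lowered.

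By Stein interpolation, part 2 applies to any semigroup that is analytic and contractive on a sector in $L^2$ and contractive on $L^r$, for all $p$ strictly between $2$ and $r$. With Proposition 5 below, it therefore contains the functional calculus theorem of [MP]. It also covers unbounded drifts and complex potentials, which [MP] leaves for future work.

Both proofs use the heat-flow method of [DV, CD1, CD2]. For Theorem A we cut the mixed term of the Nazarov–Treil Bellman function [NT] into compactly supported pieces. For Theorem B we use a different Bellman function, a partial Legendre transform. The two proofs are independent.

## 2. Contractivity and energy estimates

In Sections 2 and 3, all forms are $(\lambda,M)$-forms, and $\iint$ means $\int_0^\infty\int_\Omega dx\,dt$.

For $w\in\mathcal F$ put $Rw=(\operatorname{sgn}w\otimes\nabla|w|,0)$, where $\operatorname{sgn}w=w/|w|$ and $\operatorname{sgn}0=0$. Since $\partial_j|w|=\operatorname{Re}(\partial_jw|\operatorname{sgn}w)$,
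$$\operatorname{Re}(Dw|Rw)=|Rw|^2\le|Dw|^2. \tag{5}$$
We have $Dw=0$ a.e. on $\{w=0\}$. Expressions such as $|w|^{r-2}|Dw|^2$ are taken to be zero there.

**Lemma 1.** *Let $\mathscr V,\mathscr W$ be compatible, $u\in\mathcal F\subset\mathscr V$ and $v\in\mathscr W$. If $\Psi:\mathbb C^N\times\mathbb C^N\to\mathbb C^N$ is Lipschitz and $\Psi(0,\cdot)=0$, then $\Psi(u,v)\in\mathcal F$.*

*Proof.* We have $|\Psi(u,v)|\le C|u|$ and $|\nabla\Psi(u,v)|\le C(|\nabla u|+|\nabla v|)$. So only membership in $\mathscr V$ is at issue, and case (b) is clear.

In the other cases take $u_k\to u$ in $W^{1,2}$ from the class whose closure defines $\mathscr V$. In cases (a) and (c) put $v_k=v$. Then $\Psi(u_k,v_k)$ is supported in $\operatorname{supp}u_k$, so it lies in $\mathscr V$. In case (d), compatibility provides $v_k\in C_c^\infty(\mathbb R^d)$ with $v_k\to v$ in $W^{1,2}(\Omega)$. Then $\Psi(u_k,v_k)$ is Lipschitz with compact support in $\mathbb R^d\setminus\Gamma$, so it lies in $\mathscr V$ by mollification.

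In every case $\Psi(u_k,v_k)$ is bounded in $W^{1,2}$ and converges to $\Psi(u,v)$ in $L^2$. Since $\mathscr V$ is weakly closed, the lemma follows. ∎

The next lemma is a version of the dissipativity criterion of Cialdea and Maz'ya [CM].

**Lemma 2.** *Let $1<r<\infty$ and $\tau=1-2/r$. Suppose that*
$$\operatorname{Re}\int_\Omega\big(\mathbf A(Dw-\tau1_ERw)\,\big|\,Dw+\tau1_ERw\big)\ge0 \tag{6}$$
*for all $w\in\mathcal F$ and all sets $E=\{1/k<|w|<k\}$, $k>1$. Then $r\in I(\mathfrak a)$. In particular, $r\in I(\mathfrak a)$ whenever $|1/r-1/2|\le\lambda/(6M)$.*

*Proof.* Let $f\in L^2\cap L^r$ and $u=T_tf$. Put
$$\rho_k(y)=\min(\max(y,1/k),k)^{r/2-1},\qquad\Phi_k(x)=\int_0^xy\,\rho_k(y)^2dy.$$
Write $\rho=\rho_k(|u|)$. By Lemma 1, $w=\rho u$ and $\rho^2u$ belong to $\mathcal F$. Let $E=\{1/k<|u|<k\}=\{k^{-r/2}<|w|<k^{r/2}\}$. The chain rule gives
$$Dw=\rho\big(Du+(\tfrac r2-1)1_ERu\big),\qquad \tau1_ERw=\rho(\tfrac r2-1)1_ERu. \tag{7}$$
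Hence $Dw-\tau1_ERw=\rho Du$ and $Dw+\tau1_ERw=\rho^{-1}D(\rho^2u)$. By (6),
$$\frac d{dt}\int\Phi_k(|u|)=-\operatorname{Re}\mathfrak a(u,\rho^2u)\le0.$$
Now $\Phi_k(x)\le x^2/2+x^r/r$, and $\Phi_k(x)\to x^r/r$ as $k\to\infty$. Fatou's lemma and dominated convergence give $\|T_tf\|_r\le\|f\|_r$.

For the last assertion, the left side of (6) is at least $(\lambda-3M|\tau|)\|Dw\|_2^2$ by (5). ∎

Under pointwise hypotheses on the coefficients, estimates like the following appear in [E, MP]. We obtain it from contractivity by Harnack's inequality.

**Lemma 3.** *If $r$ is $\varepsilon$-interior for $\mathfrak a$, $f\in L^2\cap L^r$ and $u=T_tf$, then*
$$\iint|u|^{r-2}|Du|^2\le C(r,\varepsilon,\lambda,M)\|f\|_r^r.$$

*Proof.* Let $\delta=\min(\varepsilon,\lambda/(6M))$, and consider the strip
$$\min(\tfrac12,\tfrac1r)-\delta<\operatorname{Re}z<\max(\tfrac12,\tfrac1r)+\delta.$$
By Lemma 2, $1/\operatorname{Re}z\in I(\mathfrak a)$ throughout this strip. So $S_k=k(k+L)^{-1}$ is a contraction on $L^{1/\operatorname{Re}z}$.

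For a simple function $w\in L^2$, the function
$$G(z)=\|w\|_2^2-\big\langle S_k(|w|^{2z}\operatorname{sgn}w),\,|w|^{2-2\bar z}\operatorname{sgn}w\big\rangle$$
is entire. By Hölder's inequality, $\operatorname{Re}G\ge0$ in the strip. Harnack's inequality gives $\operatorname{Re}G(1/2)\le C\operatorname{Re}G(1/r)$ with $C=C(r,\delta)$. That is,
$$\operatorname{Re}\langle w-S_kw,w\rangle\le C\operatorname{Re}\langle u-S_ku,J_ru\rangle,\qquad w=|u|^{r/2}\operatorname{sgn}u, \tag{8}$$
for simple $u$. By approximation, (8) holds for all $u\in L^2\cap L^r$.

By interpolation, $T_t$ extends to a $C_0$-semigroup on $L^r$. Call its generator $-L_r$. Suppose first that $f\in L^2\cap\operatorname{Dom}(L_r)$. Fix $t>0$, and let $u=T_tf$ and $w_k=S_kw$, with $w$ as in (8). Since $k(w-w_k)=Lw_k$,
$$k\operatorname{Re}\langle w-w_k,w\rangle=\operatorname{Re}\mathfrak a(w_k,w_k)+k\|w-w_k\|_2^2\ge\lambda\|Dw_k\|_2^2.$$
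As $k\to\infty$, we have $w_k\to w$ in $L^2$ and $k(u-S_ku)\to L_ru$ in $L^r$. By (8) and weak compactness, $w\in\mathcal F$ and
$$\lambda\|Dw\|_2^2\le C\operatorname{Re}\langle L_ru,J_ru\rangle=-\frac Cr\frac d{dt}\|u\|_r^r.$$

By (7) and locality of weak derivatives, $Dw=|u|^{r/2-1}(Du+(\frac r2-1)Ru)$ a.e. on $\{u\ne0\}$. So (5) gives
$$|Dw|^2=|u|^{r-2}\big(|Du|^2+(\tfrac{r^2}4-1)|Ru|^2\big)\ge\tfrac14|u|^{r-2}|Du|^2.$$
Integrating in $t$ proves the lemma for such $f$.

For general $f$, apply this to $S_kf$. We have $\|S_kf\|_r\le\|f\|_r$, and $T_tS_kf\to T_tf$ in $\mathcal F$ for each $t>0$. Fatou's lemma, first in $x$ and then in $t$, finishes the proof. ∎

## 3. Proof of Theorem A

The main step replaces the weight $|u|^{r-2}$ in Lemma 3 by a power of a solution of a different equation.

**Proposition 4.** *Let $\mathfrak a,\mathfrak b$ have compatible boundary conditions. Let $r>2$ be $\varepsilon$-interior for $\mathfrak a$, and let $s\in(1,\infty)$ be $\varepsilon$-interior for $\mathfrak b$. For $f\in L^2\cap L^r$ and $g\in L^2\cap L^s$, put $u=T_t^{\mathfrak a}f$ and $v=T_t^{\mathfrak b}g$. Then*
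$$\iint|v|^{s(1-2/r)}|D_{\mathfrak a}u|^2\le C(r,s,\varepsilon,\lambda,M)\big(\|f\|_r^r+\|g\|_s^s\big).$$

*Proof.* Let $\mathbf A,\mathbf B$ be the coefficient matrices. Fix smooth functions $\chi,\psi:[0,\infty)\to[0,1]$ such that $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, $\psi=1$ on $[2,3]$, and $\psi=0$ outside $(1,4)$.

*Step 1: one level.* For numbers $a,b>0$ let
$$\Phi(\zeta,\eta)=\tfrac12|\zeta|^2\chi(|\zeta|/a)^2\,\psi(|\eta|/b)^2.$$
This function is smooth and supported in $\{|\zeta|\le2a,\ b\le|\eta|\le4b\}$. Its real derivatives satisfy the following bounds in operator norm, with absolute constants:
$$|\Phi_\zeta|\le C|\zeta|,\quad|\Phi_\eta|\le C\tfrac{a^2}{b^2}|\eta|,\quad|\Phi_{\zeta\zeta}|\le C,\quad|\Phi_{\zeta\eta}|\le C\tfrac ab\,\psi(|\eta|/b),\quad|\Phi_{\eta\eta}|\le C\tfrac{a^2}{b^2}. \tag{9}$$

Put $h=\psi(|v|/b)$, $z=h\,\chi(|u|/a)\,u$ and $\mathcal E(t)=\int\Phi(u,v)$. From now on, derivatives of $\Phi$ are evaluated at $(u,v)$. By Lemma 1, $z,\Phi_\zeta\in\mathcal F_{\mathfrak a}$ and $\Phi_\eta\in\mathcal F_{\mathfrak b}$. The function $\mathcal E$ is continuous on $[0,\infty)$, and for $t>0$
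$$-\mathcal E'=\operatorname{Re}\mathfrak a(u,\Phi_\zeta)+\operatorname{Re}\mathfrak b(v,\Phi_\eta).$$

Define
$$\Xi=1_{\{|u|<a\}}\,h\,D_{\mathfrak a}u,\qquad X=|\Xi|,$$
$$Y=\tfrac ab\,1_{\{b\le|v|\le4b\}}|D_{\mathfrak b}v|,\qquad Z=1_{\{a\le|u|\le2a\}}|D_{\mathfrak a}u|.$$
Then $a|\nabla h|\le CY$. We claim that a.e.
$$|D_{\mathfrak a}z-\Xi|\le C(Y+Z), \tag{10}$$
$$\big|(\mathbf AD_{\mathfrak a}u\,|\,D_{\mathfrak a}\Phi_\zeta)-(\mathbf A\Xi\,|\,\Xi)\big|\le C(XY+ZY+Z^2), \tag{11}$$
$$\big|(\mathbf BD_{\mathfrak b}v\,|\,D_{\mathfrak b}\Phi_\eta)\big|\le CY(X+Y+Z). \tag{12}$$

On $\{|u|<a\}$ we have $z=hu$ and $\Phi_\zeta=h^2u$. There,
$$D_{\mathfrak a}z=\Xi+(u\otimes\nabla h,0),\qquad D_{\mathfrak a}\Phi_\zeta=h\big(\Xi+2(u\otimes\nabla h,0)\big),$$
which gives (10) and (11). On $\{a\le|u|\le2a\}$ we have $\Xi=0$ and $|D_{\mathfrak a}z|+|D_{\mathfrak a}\Phi_\zeta|\le C(Y+Z)$, which again gives (10) and (11). On $\{|u|>2a\}$ their left sides vanish. Finally, (12) follows from (9) and the bound $1_{\{|u|\le2a\}}h|\nabla u|\le X+Z$.

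By (10), we may replace $(\mathbf A\Xi|\Xi)$ by $(\mathbf AD_{\mathfrak a}z|D_{\mathfrak a}z)$ at a cost of $C(Y+Z)(X+Y+Z)$. Therefore
$$-\mathcal E'\ge\operatorname{Re}\mathfrak a(z,z)-C\int(Y+Z)(X+Y+Z).$$
Apply coercivity to $z$, and use $|D_{\mathfrak a}z|^2\ge X^2/2-C(Y+Z)^2$. Young's inequality then gives
$$-\mathcal E'\ge\frac\lambda4\int X^2-C\int(Y^2+Z^2).$$
Since $\mathcal E\ge0$ and $\mathcal E(0)\le2a^2\big|\{|g|\ge b\}\big|$, we obtain
$$\iint X^2\le Ca^2\big|\{|g|\ge b\}\big|+C\iint(Y^2+Z^2), \tag{13}$$
with $C$ independent of $a$ and $b$.

*Step 2: integration over levels.* Take $a=\ell^{1/r}$ and $b=\ell^{1/s}$, and integrate (13) against $\ell^{-2/r}d\ell$ over $(0,\infty)$. All terms are nonnegative, so Tonelli's theorem applies. The first term on the right gives $C\|g\|_s^s$. For the others,
$$\int_0^\infty Y^2\ell^{-2/r}d\ell=|D_{\mathfrak b}v|^2\int_{4^{-s}|v|^s}^{|v|^s}\ell^{-2/s}d\ell=C_s|v|^{s-2}|D_{\mathfrak b}v|^2,$$
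$$\int_0^\infty Z^2\ell^{-2/r}d\ell=C_r|u|^{r-2}|D_{\mathfrak a}u|^2.$$
Lemma 3 bounds the space-time integrals of both.

On the set $\{|u|^r<3^{-s}|v|^s\}$ we have $X=|D_{\mathfrak a}u|$ whenever $3^{-s}|v|^s\le\ell\le2^{-s}|v|^s$. So on this set
$$\int_0^\infty X^2\ell^{-2/r}d\ell\ge c\,|v|^{s(1-2/r)}|D_{\mathfrak a}u|^2.$$
On its complement, $|v|^{s(1-2/r)}\le C|u|^{r-2}$, and Lemma 3 applies directly. ∎

*Proof of Theorem A.* Normalize $\|f_j\|_{p_j}=1$ and put $H=\max_j|u_j|^{p_j}$. For $i=1,2$ we claim that
$$\iint_{\{H>0\}}H^{1-2/p_i}|D_iu_i|^2\le C.$$
If $p_i\le2$, then $H^{1-2/p_i}\le|u_i|^{p_i-2}$ where $u_i\neq0$, and Lemma 3 applies. If $p_i>2$, then $H^{1-2/p_i}\le\sum_j|u_j|^{p_j(1-2/p_i)}$, and Proposition 4 applies to each term.

On $\{H>0\}$ we have $\prod_{j\ge3}|u_j|\le H^{1/2-1/p_1}H^{1/2-1/p_2}$. On $\{H=0\}$ the integrand in the theorem vanishes a.e. The Cauchy–Schwarz inequality finishes the proof. ∎

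## 4. Comparison with earlier hypotheses, and sharpness

**Proposition 5.** *Let the coefficients of (1) belong to $\mathcal{BP}_p$, and put $m=|V|$. Then the form of (1) is a $(\lambda,M)$-form, and both $p$ and $q$ are $\varepsilon$-interior for it. The constants $\lambda,M,\varepsilon$ depend only on $p,\alpha,\sigma,\mu,K,\|A\|_\infty$.*

*Proof.* By (2), $\|Dw\|_2^2\le(2+\alpha)\int(|\nabla w|^2+V_+|w|^2)$. Hence $\mathcal F$ is the form domain used in [MP].

For $|\tau|<1$ and $\xi\in\mathbb C^d$, put $\xi_\pm=\xi\pm\tau\operatorname{Re}\xi$ and
$$G_\tau(\xi)=\operatorname{Re}\big[(A\xi_-|\xi_+)+b\cdot\xi_-+(c|\xi_+)\big].$$
Let $\tau_0=|1-2/p|$. If $r\in\{p,q\}$ and $\tau=1-2/r=\pm\tau_0$, then
$$\mathcal J_r\xi_-=\xi_+,\qquad|\xi_-|\ge(1-\tau_0)|\xi|,\qquad\operatorname{Re}(\xi_-|\xi_+)\ge(1-\tau_0^2)|\xi|^2=\tfrac4{pq}|\xi|^2.$$
So (3), applied to $\xi_-$, gives a constant $\mu'>0$ such that for $\tau=\pm\tau_0$
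$$G_\tau(\xi)\ge\alpha|\xi|^2-(1-\sigma)V_++2\mu'(|\xi|^2+V_+). \tag{14}$$
The function $\tau\mapsto G_\tau(\xi)$ is a quadratic with leading coefficient $-\operatorname{Re}(A\operatorname{Re}\xi|\operatorname{Re}\xi)\le0$. By concavity, (14) holds for all $|\tau|\le\tau_0$.

The case $\tau=0$ implies $|\bar b+c|^2\le4\|A\|_\infty V_+$. Thus $|b|+|c|\le C\sqrt{V_+}$, and $\mathbf A$ is bounded. It also follows that $|\partial_\tau G_\tau(\xi)|\le C(|\xi|^2+V_+)$. So for a suitable $\varepsilon>0$, (14) holds for all $|\tau|\le\tau_0+2\varepsilon<1$ with $\mu'$ in place of $2\mu'$.

Take such a $\tau$ and $w\in\mathcal F$. With $\xi=\nabla w/w$, the left side of (6) equals
$$\int_{\{w\ne0\}}|w|^2\big(G_{\tau1_E}(\xi)+V\big).$$
By (14) and (2), this is at least
$$\mu'\int\big(|\nabla w|^2+V_+|w|^2\big)\ge\frac{\mu'}{2+\alpha}\|Dw\|_2^2.$$
Taking $\tau=0$ gives coercivity, and Lemma 2 gives the rest. ∎

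Hence Theorem A contains (4). The case where $b,c,V,\alpha$ vanish gives the trilinear statement of Section 1.2.

**An example outside $\mathcal{BP}_p$.** On $\mathbb R^d$, $d\ge3$, consider $-\operatorname{div}A\nabla+b\cdot\nabla+iV_0$. Let $A$ be $p$-elliptic, let $b,V_0$ be real with $\operatorname{div}b=0$, and let $|b|^2+|V_0|\le K|x|^{-2}$ with $K$ arbitrary. Take $m=|x|^{-2}$.

The potential contributes nothing to (6). The drift contributes $\int b\cdot\nabla(\gamma^2)=0$, where $\gamma\in W^{1,2}$ is a real Lipschitz function of $|w|$. So the form is coercive by Hardy's inequality, and $p$ is interior by Lemma 2. Unless $b=0$ and $V_0=0$, this operator belongs to no class $\mathcal{BP}_r$.

**Sharpness.** Let $\mathfrak a$ be a scalar $(\lambda,M)$-form with Dirichlet or Neumann conditions. Let $\mathfrak a^{(k)}$ be the sum of $k$ copies of $\mathfrak a$ acting in separate variables on $\Omega^k$, with the same type of boundary condition. For the weight $\sum_im(x_i)$ we have $|Du|^2=\sum_i|D_{x_i}u|^2$, so $\mathfrak a^{(k)}$ is again a $(\lambda,M)$-form. By Fubini's theorem its semigroup is $T_t^{\otimes k}$.

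**Proposition 6.** *Let $C_k$ be the best constant in the $L^p\times L^q$ bilinear embedding for $\mathfrak a^{(k)}$ and its adjoint form. If $p$ is in the interior of $I(\mathfrak a)$, then $\sup_kC_k<\infty$. If $p\notin I(\mathfrak a)$, then $C_k\to\infty$.*

*Proof.* Tensor powers of an $L^r$-contraction are $L^r$-contractions. So the first assertion follows from Theorem A and duality.

For the second, use the identity
$$\langle f,g\rangle-\langle T_{2t}f,g\rangle=2\int_0^t\mathfrak a(T_sf,T_s^*g)\,ds.$$
Applied to $\mathfrak a^{(k)}$, $f^{\otimes k}$ and $g^{\otimes k}$, it gives $|\langle T_{2t}f,g\rangle|^k\le1+2MC_k$ for $f,g\in L^2$ with $\|f\|_p=\|g\|_q=1$. If $p\notin I(\mathfrak a)$, we can choose $f,g,t$ with $|\langle T_{2t}f,g\rangle|>1$. ∎

## 5. Proof of Theorem B

The statement is symmetric under passing to adjoints, so assume $1<p\le2\le q$. For vectors $\xi,h$ define the Bregman divergence
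$$B_r(\xi,h)=\tfrac1r|\xi+h|^r-\tfrac1r|\xi|^r-\operatorname{Re}(h|J_r\xi)\ge0.$$

### 5.1. One contraction

The following is a "shifted Young inequality" in the sense of [DE], with the constant we need.

**Lemma 7.** *Let $\zeta,h\in\mathbb C$ and $W,k\in\mathbb C^2$, with $|\zeta|\le|W|^{q-1}$. For $0<\delta\le1$,*
$$|h||k|\le\frac{8(q-1)}\delta B_p(\zeta,h)+\delta B_q(W,k).$$

*Proof.* Assume $h\ne0$ and put $a=|W|^{q-1}$. The Hessian of $|\cdot|^p/p$ is at least $(p-1)|\cdot|^{p-2}$. Since $(p-1)(q-1)=1$, Taylor's formula gives
$$B_p(\zeta,h)\ge\frac{p-1}2|h|^2(|\zeta|+|h|)^{p-2}\ge\frac{|h|^2\max(a,|h|)^{p-2}}{4(q-1)}. \tag{15}$$
We also have
$$B_q(W,k)\ge\tfrac12|W|^{q-2}|k|^2,\qquad B_q(W,k)\ge\tfrac2q|k/2|^q. \tag{16}$$
The first inequality is convexity of $x\mapsto x^{q/2}$ at $x=|W|^2$. The second follows from $B_q(W,k/2)\ge0$ and Clarkson's inequality
$$|W+k/2|^q+|k/2|^q\le\tfrac12\big(|W|^q+|W+k|^q\big).$$

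If $|h|\le a$, we use $a^{2-p}=|W|^{q-2}$ to write
$$|h||k|\le\frac1{2\delta}a^{p-2}|h|^2+\frac\delta2|W|^{q-2}|k|^2.$$
If $|h|>a$, Young's inequality gives
$$|h||k|\le\frac{\delta^{1-p}}p|2h|^p+\frac\delta q|k/2|^q\le\frac2\delta|h|^p+\frac\delta q|k/2|^q.$$
In both cases (15) and (16) finish the proof. ∎

**Lemma 8.** *Let $T$ be a contraction on $L^p$. Let $U=(u,y)\in L^p(\mathcal X;\mathbb C^2)$ and $W=J_pU$. For $0<\delta\le1$, with $T^*$ acting on each component,*
$$\int|u-Tu|\,|W-T^*W|\le\frac{8(q-1)}\delta\operatorname{Re}\langle u-Tu,J_pu\rangle+\delta\operatorname{Re}\langle U,W-T^*W\rangle.$$

*Proof.* The operator $T^*$ is a contraction on $L^q(\mathcal X;\mathbb C^2)$. This is the Marcinkiewicz–Zygmund theorem: apply the scalar bound to $(W|e)$, and use that the average of $|(W|e)|^q$ over unit vectors $e\in\mathbb C^2$ is a constant multiple of $|W|^q$.

Since $J_qW=U$, contractivity and the definition of $B_r$ give
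$$\int B_p(u,Tu-u)\le\operatorname{Re}\langle u-Tu,J_pu\rangle,\qquad\int B_q(W,T^*W-W)\le\operatorname{Re}\langle U,W-T^*W\rangle.$$
Now integrate Lemma 7, noting that $|u|\le|U|=|W|^{q-1}$. ∎

### 5.2. The Bellman function

For $\zeta,\eta\in\mathbb C$ define
$$Q(\zeta,\eta)=\max_{y\in\mathbb C}\Big[\operatorname{Re}(y\bar\eta)-\tfrac1p\big(|\zeta|^2+|y|^2\big)^{p/2}\Big].$$
The choice $y=0$ gives a lower bound, and Young's inequality gives an upper bound:
$$-|\zeta|^p/p\le Q(\zeta,\eta)\le|\eta|^q/q. \tag{17}$$

The bracket is strictly concave in $y$ and tends to $-\infty$ as $|y|\to\infty$. Its unique maximizer $y=y(\zeta,\eta)$ satisfies
$$J_p(\zeta,y)=(w,\eta), \tag{18}$$
where the first component defines $w=w(\zeta,\eta)$. Since $p\le2$, we have $|w|\le|\zeta|^{p-1}$. If $|y|\ge|\zeta|$, then $|\eta|\ge2^{p/2-1}|y|^{p-1}$. Hence in all cases
$$|w|\le|\zeta|^{p-1},\qquad|y|\le|\zeta|+C_p|\eta|^{q-1}. \tag{19}$$

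The maximizer is unique and locally bounded, hence continuous. The increment of $Q$ between two points lies between the increments of the bracket with $y$ frozen at either maximizer. So $Q$ is $C^1$, with
$$dQ=-\operatorname{Re}(\bar w\,d\zeta)+\operatorname{Re}(\bar y\,d\eta).$$
By (19), the map $(u,v)\mapsto(w(u,v),y(u,v))$ is continuous from $L^p\times L^q$ to $L^q\times L^p$. Consequently the functional $\int Q(u,v)$ is $C^1$ on $L^p\times L^q$. Its derivative in the direction $(\dot u,\dot v)$ is
$$-\operatorname{Re}\langle\dot u,w\rangle+\operatorname{Re}\langle y,\dot v\rangle. \tag{20}$$

### 5.3. The flow

Put $\Lambda=L^\beta$, $\Delta_t=1-T_t$ and $\kappa=2-2^\beta\in(0,1)$. We use the standard facts on subordination [SSV]. The operators $P_s$ form a $C_0$-semigroup of contractions that leaves $\operatorname{Dom}(L)$ invariant. Moreover $\operatorname{Dom}(L)\subset\operatorname{Dom}(\Lambda)$, and
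$$\Lambda u=\int_0^\infty\Delta_tu\,d\nu(t),\qquad u\in\operatorname{Dom}(L),$$
with absolute convergence. The same holds for the adjoints on $L^q$.

Since $\Delta_t^2=2\Delta_t-\Delta_{2t}$, a change of variable gives Marchaud's formula $\kappa\Lambda u=\int\Delta_t^2u\,d\nu$. Thus
$$\kappa\langle\Lambda u,w\rangle=\int_0^\infty\langle\Delta_tu,\Delta_t^*w\rangle\,d\nu(t),\qquad u\in\operatorname{Dom}(L),\ w\in L^q. \tag{21}$$

By density and Fatou's lemma, we may assume $f\in\operatorname{Dom}(L)$, $g\in\operatorname{Dom}(L^*)$ and $\|f\|_p=\|g\|_q=1$. Put $u=P_sf$ and $v=P_s^*g$. With $y=y(u,v)$ and $w=w(u,v)$, set
$$U=(u,y),\qquad W=(w,v).$$
By (18), $W=J_pU$. Define
$$\mathcal E(s)=\int Q(u,v)\,dx,\qquad\mathcal K(s)=\int_0^\infty\!\!\int|\Delta_tu|\,|\Delta_t^*W|\,dx\,d\nu(t).$$
By (20),
$$\mathcal E'=\operatorname{Re}\langle\Lambda u,w\rangle-\operatorname{Re}\langle y,\Lambda^*v\rangle. \tag{22}$$

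Apply Lemma 8 to $T_t$, and write
$$\langle U,\Delta_t^*W\rangle=\langle\Delta_tu,w\rangle+\langle y,\Delta_t^*v\rangle.$$
The differences now fall only on $u\in\operatorname{Dom}(L)$ and $v\in\operatorname{Dom}(L^*)$. So we may integrate against $\nu$, and obtain
$$\mathcal K\le\frac{8(q-1)}\delta\operatorname{Re}\langle\Lambda u,J_pu\rangle+\delta\operatorname{Re}\big(\langle\Lambda u,w\rangle+\langle y,\Lambda^*v\rangle\big).$$
In particular $\mathcal K<\infty$. By (22) and (21),
$$\operatorname{Re}\big(\langle\Lambda u,w\rangle+\langle y,\Lambda^*v\rangle\big)=-\mathcal E'+2\operatorname{Re}\langle\Lambda u,w\rangle\le-\mathcal E'+\frac2\kappa\mathcal K.$$

Choose $\delta=\kappa/4$ and absorb $\mathcal K/2$ on the left. Since $\operatorname{Re}\langle\Lambda u,J_pu\rangle=-\frac1p\frac d{ds}\|u\|_p^p$, we get
$$\mathcal K(s)\le-\frac d{ds}\Big[\frac{64(q-1)}{\kappa p}\|u\|_p^p+\frac\kappa2\,\mathcal E\Big].$$
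By (17), the bracket is nonnegative for all $s$. At $s=0$ it is at most
$$\frac{64(q-1)}{\kappa p}+\frac\kappa{2q}\le\frac{64(q-1)}\kappa.$$
Finally, $|\Delta_t^*v|\le|\Delta_t^*W|$. Integration in $s$ proves Theorem B. ∎

## 6. Proof of Corollary C

The passage from a bilinear estimate to a functional calculus is due to Cowling, Doust, McIntosh and Yagi [CDMY]. We give the argument in order to track the constant.

*Part 1.* Choose $\beta<1$ and $\omega$, depending only on $\theta$, with $\pi/2<\omega<\beta\theta$. Let $f\in\operatorname{Dom}(L)$ and $g\in L^q$. Formula (21) is valid for every $p$. Together with Theorem B it gives
$$\int_0^\infty|\langle\Lambda P_sf,g\rangle|\,ds=2\int_0^\infty|\langle\Lambda P_sf,P_s^*g\rangle|\,ds\le\frac{128(p^*-1)}{\kappa^2}\|f\|_p\|g\|_q. \tag{23}$$

Put $H(z)=h(z^{1/\beta})$, so that $H\in H_0^\infty(\Sigma_{\beta\theta})$. The composition rule [Ha] gives
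$$h(L)=H(\Lambda)=\frac1{2\pi i}\int_{\partial\Sigma_\omega}H(z)(z-\Lambda)^{-1}dz.$$
For $\operatorname{Re}z<0$,
$$(z-\Lambda)^{-1}f=\frac fz-\frac1z\int_0^\infty e^{sz}\Lambda P_sf\,ds.$$
Also $\int_{\partial\Sigma_\omega}H(z)\,dz/z=0$. By (23) and Fubini's theorem,
$$\langle h(L)f,g\rangle=\int_0^\infty k(s)\langle\Lambda P_sf,g\rangle\,ds,\qquad k(s)=-\frac1{2\pi i}\int_{\partial\Sigma_\omega}e^{sz}H(z)\frac{dz}z.$$
Replace the part of the contour in $\{|z|<1/s\}$ by the arc $\{|z|=1/s,\ |\arg z|\le\omega\}$. This shows that $|k(s)|\le C_\omega\sup|h|$. Now (23) proves part 1.

*Part 2.* We may assume $\theta<\pi/2$. Choose $0<\phi'<\phi$ and $\pi/2-\phi'<\theta_2<\theta_1<\theta$. Let $F(\zeta)=h(e^\zeta)$, and define
$$F_\pm(\zeta)=\pm\frac1{2\pi i}\int_{\mathbb R\mp i\theta_1}F(\xi)\,\frac{e^{-(\xi-\zeta)^2}}{\xi-\zeta}\,d\xi,\qquad\pm\operatorname{Im}\zeta>-\theta_1.$$
By Cauchy's formula, $F=F_++F_-$ for $|\operatorname{Im}\zeta|<\theta_1$. On the strip $-\theta_2<\pm\operatorname{Im}\zeta<2\pi$, the function $F_\pm$ is holomorphic and bounded by $C_{\theta,\phi}\sup|h|$. It also decays exponentially there as $|\operatorname{Re}\zeta|\to\infty$.

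Hence $h_\pm(z)=F_\pm(\log z\pm i\phi')$ belongs to $H_0^\infty(\Sigma_{\theta_2+\phi'})$, and
$$h(L)=h_+(e^{-i\phi'}L)+h_-(e^{i\phi'}L).$$
The operators $-e^{\pm i\phi'}L$ generate contraction semigroups, and $\pi/2<\theta_2+\phi'<\pi$. So part 1 applies to both terms.

Finally, a bounded $H^\infty$-calculus of angle less than $\pi/2$ on $L^p$ implies maximal regularity [KW]. ∎

**Limits of the results.** Theorem A does not treat the endpoints of $I(\mathfrak a)$, and it keeps the compatibility assumption of [MP]. Theorem B and Corollary C concern scalar $L^p$. The maximal regularity statement uses contractivity on a sector, not only on the real axis.
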